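# A unique invariant measure does not imply ergodicity for finite-range particle systems in dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge2$ we construct a translation-invariant, finite-range, finite-state interacting particle system on $\mathbb Z^d$ that has exactly one invariant measure and is not ergodic. Uniqueness holds among all probability measures, and the dimension is optimal. In a separate construction, for $d\ge3$, we obtain time-periodic orbits with finite-range, strictly positive rates.

## 1. Background and results

An interacting particle system (IPS) here is a continuous-time Markov process on $E^{\mathbb Z^d}$, with $E$ finite, in the sense of Liggett [L, Chapter I]. Its semigroup is $S(t)$. It is *ergodic* if it has a unique invariant measure and $\mu S(t)$ converges to this measure for every $\mu$. Liggett [L, Chapter I, Problem 4] asked whether uniqueness alone implies ergodicity.

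The best previous results I know are the following.

* For finite-range systems on $\mathbb Z$, every limit point of $\mu S(t)$ is invariant, so the answer is yes (Mountford [M]; Ramírez and Varadhan [RV]). Jahnel and Köppl [JKö3] extended this in 2026 to exponentially decaying interactions.
* For $d\ge3$, Jahnel and Külske [JKü], following ideas of Maes and Shlosman [MS], built a system with a periodic orbit and a unique *translation-invariant* invariant measure. Its rates are quasilocal rather than of finite range, and other invariant measures are not excluded.
* Jahnel and Köppl [JKö2] obtained the same conclusion in $d=1,2$ with long-range rates.
* In $d=2$, short-range reversible systems with positive rates have no nontrivial periodic orbits [JKö1]. Whether Mountford's theorem extends to $d=2$ is left open in [JKö3], where this case is said to be believed similar to $d=1$.
* In discrete time a counterexample is due to Chassaing and Mairesse [CM].

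**Theorem 1.** *For every $d\ge2$ there is a translation-invariant finite-range IPS on $\mathbb Z^d$, with a distinguished empty local state, such that:*

1. *The point mass $\delta_\varnothing$ on the empty configuration is the only invariant probability measure.*
2. *There are a configuration $\eta$, a finite box $B^*$ and deterministic times $t_i\to\infty$ with*
$$\mathbb P_\eta(B^*\text{ is not empty at time }t_i)\ge\tfrac14\quad\text{for all }i.$$

Thus, for finite-range systems on $\mathbb Z^d$, uniqueness implies ergodicity if and only if $d=1$. Compared with [JKü], uniqueness is unrestricted, the range is finite, and $d=2$ is included.

Since $\delta_\eta S(t)$ has a non-invariant limit point, Mountford's theorem fails in $d=2$. The system has no nontrivial periodic orbit, because the time average of such an orbit would have to be $\delta_\varnothing$. So weak time-translation symmetry breaking, in the sense of [JKö3], does not imply the strong form.

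The system of Theorem 1 has an absorbing state, its transitions change several sites, and $\eta$ is not translation invariant. The example of [JKü] is nondegenerate and has a translation-invariant orbit. Our second result achieves those features with finite range.

**Theorem 2.** *For every $d\ge3$ there is a translation-invariant finite-range IPS with single-site updates, all of strictly positive rate, and a translation-invariant measure $\mu$ such that $t\mapsto\mu S(t)$ has minimal period $2\pi$.*

No uniqueness statement is claimed in Theorem 2.

**Idea of Theorem 1.** Particles move only to the right and are lost in collisions, which forces uniqueness. To defeat convergence, two sparse lattices of particles slide through each other, each acting as a clock for the other. At every tick, particles average their positions with those of neighbours. After a prescribed number of ticks, the lattices halve their spacing. Averaging across rows suppresses the noise so well that the spacing becomes bounded at a deterministic place and time.

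The design borrows from accumulating signal machines [D] and Hammersley's harness process [H]. Törmä's uniquely ergodic cellular automaton [T] is a deterministic relative.

It suffices to prove Theorem 1 for $d=2$. For $d>2$, run independent copies in parallel planes; each planar marginal of an invariant measure is invariant. A site $(x,y)$ has *column* $x$ and *row* $y$.

## 2. The particle system

Let $\Lambda\ge16$ be an even integer, fixed in §2.3, and put
$$K_k=(2\Lambda-1)\Lambda^k,\qquad W_k=2^k .$$

### 2.1 A deterministic controller

We use the firing squad theorem [W, B]. It provides a finite nearest-neighbour cellular automaton with the following property. On a segment of $K+1$ quiescent sites, with a "general" placed at one end, all sites enter a firing state for the first time at step $2K$.

Let $c_k$ be the configuration on $\mathbb Z$ in which $0$ is marked *centre*, $\pm K_k$ are marked *end*, and all other sites are *blank*.

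**Lemma 3.** *There are a finite set $Q$ with a subset of firing states, a cellular automaton rule $F:Q^3\to Q$, and a map $g:Q\to Q$ such that, for all $k\ge2$, starting from $c_k$:*

* *no site fires before step $2K_k$, and all sites $|j|\le K_k$ fire at that step;*
* *their states $q_j$ at that step satisfy $g(q_j)=c_{k-1}(2j)$.*

*Proof.* On separate layers, run a firing squad on $[0,K_k]$ and its mirror image on $[-K_k,0]$. The marks delimit these segments.

On further layers, the centre sends two signals in each direction. One has speed $1$ and is reflected at the end mark. The other advances once every $4\Lambda-1$ steps. The reflected signal meets the slow one at step $2K_k-K_{k-1}/2$, at the site $\pm K_{k-1}/2$, and leaves a flag there.

Let $g$ map the centre to *centre*, flagged states to *end*, and all other states to *blank*. ∎

Since $K_{k-1}$ is even, $c_{k-1}$ is blank at every odd site.

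### 2.2 Particles and reactions

There are six *round types*, each with a direction $\sigma$ and a row offset $h(y)$.

| type | H | V | M1 | M2 | M4 | D |
|---|---|---|---|---|---|---|
| $\sigma$ | $+1$ | $-1$ | $+1$ | $+1$ | $+1$ | $+1$ |
| $h(y)$ | $0$ | $8(1+(y\bmod 8))$ | $1$ | $2$ | $4$ | $0$ |

For each type, $y\mapsto y+h(y)$ is a bijection of $\mathbb Z$.

There are twelve *kinds* of particle. Two are the *slow charger* and the *fast charger*, with jump rates $1$ and $14$. The other ten are the following five kinds in each of two *families* $v\in\{7,8\}$.

| kind | idle cell | running cell | post | outgoing probe | returning probe |
|---|---|---|---|---|---|
| jump rate | $v$ | $v+2\sigma$ | $v$ | $v+6\sigma$ | $v-6\sigma$ |

Each of these ten carries a finite *memory*: a round type, a colour in $\{0,1\}$, a residue mod $8$, a control state $q\in Q$, and a buffer in $Q$. It computes $\sigma$ and $h$ from its stored type and residue. In addition, a cell may be a *root*, and a cell or a post may be *charged*.

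A site holds at most one particle of each kind. If a particle arrives or is produced at a site already holding one of its kind, the newcomer is deleted.

Each particle jumps from $(x,y)$ to $(x+1,y)$ at its rate. If it then belongs to one of the pairs below, that pair reacts at once. If it belongs to several, one is chosen by a fixed translation-invariant priority.

**Tick.** *Two idle cells of different families are at the same site.* Each becomes a running cell. Each creates at that site a post and an outgoing probe of its own family, with a copy of its memory. If its type is D, its charge, if any, moves to the post; otherwise the post is uncharged. A root also creates one charger of each kind.

**Reflection.** *An outgoing probe is at $(x,y)$, and a post of the same family and opposite colour is at $(x,y+h)$, where $h$ is the probe's offset.* The probe becomes a returning probe and copies the post's control state. An uncharged post disappears. A charged post becomes an uncharged non-root idle cell with the same residue, type H, colour $1$ and blank control state.

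**Stop.** *A returning probe, with control state $q'$, and a running cell of the same family are at the same site.* The probe disappears. The cell becomes idle and updates its memory according to its type:

* H: store $q'$ in the buffer and take type V.
* V: replace $q$ by $F(q',q,\text{buffer})$. Take type M1 if the new state is firing, and type H otherwise.
* M1, M2, M4: take type M2, M4, D respectively.
* D: replace $q$ by $g(q)$, and take colour $0$ and type H.

Finally, after every jump and any reaction it triggers, if the arrival site holds a charger then all cells at that site become charged.

This defines a translation-invariant finite-range IPS.

### 2.3 Graphical construction

Attach $14$ rate-one Poisson clocks to each site and kind. A particle of rate $u$ jumps when one of the first $u$ clocks rings. The total rate per site is $168$, and a ring reads and changes only sites within sup-distance $64$. We use two consequences.

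**Autonomy.** The evolution in a half-plane $\{x\le X\}$ depends only on the initial state and the clocks in that half-plane. Indeed, jumps are never blocked, and reactions take place in the arrival column.

**Finite speed.** There is an integer $\kappa$, *independent of $\Lambda$*, with the following property. Let $W\ge16$. Suppose two copies of the system, on $\mathbb Z^2$ or on a torus, agree on a square $B$ at time $s$ and use the same clocks there. Then, outside an event of probability $|B|e^{-W}$, they agree during $[s,s+W]$ at all sites at distance more than $\kappa W$ from $B^c$.

To see this, note that a discrepancy at such a site requires a chain of $i=\lfloor\kappa W/128\rfloor-1$ rings at increasing times, with consecutive rings within distance $128$. The expected number of such chains leading to a given site is at most $(C_1W)^i/i!$, with $C_1$ absolute. This is at most $e^{-W}$ for large $\kappa$.

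We now fix
$$R=2\kappa+200,\qquad \Lambda=4R .$$

## 3. The invariant measure is unique

Define four masses at each site:

1. the number of roots;
2. the number of chargers;
3. the number of cells plus the number of charged particles;
4. the number of particles.

The rules have the following property. *If the masses of index less than $i$ vanish everywhere, then no reaction or charging increases mass $i$ at any site.* Roots are never created. Only roots create chargers. Without chargers no charge is created, and each new cell consumes a charge. Without cells and charges, only reflections at uncharged posts can occur.

Let $\mu$ be invariant. Assume inductively that the masses of index less than $i$ vanish $\mu$-almost surely. Fix a row. Let $m(x)\le M$ be mass $i$ in column $x$ of this row, where $M$ is a constant. Let $J(x)$ be the sum of mass times jump rate over the particles there, so that $m(x)\le J(x)\le14m(x)$. The generator satisfies
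$$\mathcal Lm(x)=J(x-1)-J(x)-\ell(x),$$
where $\ell(x)\ge0$ is the rate at which mass is destroyed at this site. By invariance, the bounded function $x\mapsto\mu(J(x))$ is nonincreasing, and
$$\sum_x\mu(\ell(x))<\infty. \tag{1}$$

Suppose $\mu(m(x_0))=a>0$. Then $\mu(m(x))\ge a/14$ for all $x\le x_0$. Take $n\ge14(M+1)/a$. Any interval $I$ of $n$ sites to the left of $x_0$ has expected mass at least $M+1$. So its mass exceeds $M$ with probability at least $1/(nM)$.

Starting from such a configuration, repeatedly move a particle of positive mass that lies in $I$ but not at its right end. The whole mass cannot fit on one site, so some of it is destroyed within $n^2M$ jumps. With probability at least $c(n)>0$, exactly the required clocks ring, in order, during $[0,1]$, and no other clock within distance $200$ of $I$ rings. By stationarity,
$$\sum_{x\in I}\mu(\ell(x))\ge \frac{c(n)}{nM}.$$
This holds for infinitely many disjoint intervals, contradicting (1).

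Hence mass $i$ vanishes. The case $i=4$ gives $\mu=\delta_\varnothing$, which is indeed invariant. This proves part 1 of Theorem 1.

## 4. A clock with bounded error

Fix a large $k_0$, chosen at the end of this section, and let $n>k_0$. Constants $c,C>0$ below do not depend on $k_0$ or $n$.

### 4.1 The schedule

The clock runs through *levels* $k=n,n-1,\dots,k_0+1$. Level $k$ consists of $2K_k$ pairs of rounds (H, V), followed by M1, M2, M4, D. Number all rounds $m=0,\dots,m_*-1$. Let $k(m)$ be the level of round $m$, and treat $m_*$ as the first round of level $k_0$. When $m$ is understood, write $k=k(m)$ and $W=W_k$.

It is convenient to use negative times. Put
$$T_k=(8\Lambda^{k+1}+7)W_k,\qquad\text{so that}\qquad T_k-T_{k-1}=(4K_k+\tfrac72)W_k .$$
The rounds of level $k$ have *tick times* $t_m=-T_k,\,-T_k+W,\,-T_k+2W,\dots$. Thus $t_m\in W\mathbb Z$. The difference $t_{m+1}-t_m$ is $W/2$ if round $m$ has type D, and $W$ otherwise. Round $m$ occupies the time interval $[s_m,s_{m+1}]$, where $s_m=t_m-W/16$.

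Put $a_0=-4W_n$ and $a_{m+1}=a_m+\sigma W/2$, where $\sigma$ is the direction of round $m$. Then $a_m=-4W$ at the start of each level, and always $a_m\in\frac W2\mathbb Z$ and $|a_m|\le4W$.

A *label* is a triple $p=(v,j,y)$ of family, index and row. Its *nominal site* at time $s_m$ is
$$(a_m+jW+vs_m,\;y).$$
Let $B_m$ be the square centred at the origin with half-side $R|t_m|+W/4$. Let $I_m$ be the set of labels whose nominal site lies in $B_m$. All nominal columns are at distance at least $3W/16$ from the vertical sides of $B_m$.

In the last four rounds of level $k$ we have $|t_m|\le5\Lambda^kW$. Hence, in those rounds,
$$|j|\le(R+9)|t_m|/W\le K_k\qquad\text{for all }(v,j,y)\in I_m. \tag{2}$$

Let $\varepsilon>0$ be the small absolute constant chosen in Lemma 4. Call the configuration at time $s_m$ **$m$-regular** if the following hold.

* **(R1)** Apart from chargers, $B_m$ contains exactly one idle cell for each $(v,j,y)\in I_m$, and nothing else. This cell lies in row $y$ and has family $v$, colour $j\bmod2$, residue $y\bmod8$, and the type of round $m$. It is a root exactly when $j=0$.
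* **(R2)** Its control state is that of site $j$ after $i$ steps of $F$ from $c_k$, where $i$ is the number of (H, V) pairs completed in this level. Before a V round, its buffer holds the state of site $j+1$.
* **(R3)** Its *error* $e_m(p)$, the actual column minus the nominal column, satisfies $|e_m(p)|\le\varepsilon W$.
* **(R4)** Before a D round, it is charged.

Let $\zeta_n$ be a $0$-regular configuration with zero errors, no chargers, and no particles outside $B_0$. We start from $\zeta_n$ at time $s_0$.

Define stochastic matrices $P_m$, acting separately on each family. For types other than D, put
$$P_me(j,y)=\tfrac12e(j,y)+\tfrac12e(j+\sigma,\,y+h(y)).$$
For type D, put
$$P_me(2j,y)=\tfrac12e(j,y)+\tfrac12e(j+1,y),\qquad P_me(2j-1,y)=e(j,y).$$

### 4.2 One round

**Lemma 4.** *Condition on the past at time $s_m$, and suppose the configuration is $m$-regular. There are random variables $\xi_m(p)$, $p\in I_{m+1}$, determined by time $s_{m+1}$, with the following properties.*

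*(a) For all deterministic weights with $|w(p)|\le1$,*
$$\mathbb E\exp\Big(\sum_pw(p)\xi_m(p)\Big)\le\exp\Big(CW\sum_pw(p)^2\Big).$$

*(b) Outside an event of probability $C|B_m|e^{-cW}$, the cells of $I_{m+1}$ undergo exactly the intended reactions described below, (R1) and (R2) hold at time $s_{m+1}$, and*
$$e_{m+1}=P_me_m+\xi_m\quad\text{on }I_{m+1}. \tag{3}$$

*Proof.* **Reduction to a torus.** Embed $B_m$ in a torus whose side is a multiple of $8W$ and whose area is at most $C|B_m|$. Keep the configuration in $B_m$ and use the same clocks. Outside $B_m$, put charged idle cells at the nominal sites, with the correct family, colour, residue and type.

The half-sides of $B_m$ and $B_{m+1}$ differ by at least $(\kappa+100)W$. By finite speed, outside an event of probability $|B_m|e^{-W}$, the two systems agree throughout the round within distance $99W$ of $B_{m+1}$. All labels used by $P_m$ in (3) belong to $I_m$. So it suffices to analyse the torus, and we define $\xi_m$ there.

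**The noiseless picture.** Suppose first that the errors vanish and every particle moves at constant speed equal to its rate. Measure time $t$ from $t_m$. Measure position by the column minus $a_m$ minus $v$ times the actual time. In units of $W$, the particles with index $j$ move as follows.

| particle | time | position |
|---|---|---|
| idle cell | $[-\frac1{16},0]$ | $j$ |
| post | $[0,\frac16]$ | $j$ |
| outgoing probe | $[0,\frac16]$ | $j+6\sigma t$ |
| returning probe | $[\frac16,\frac14]$ | $j+\sigma(2-6t)$ |
| running cell | $[0,\frac14]$ | $j+2\sigma t$ |
| idle cell | from $\frac14$ | $j+\sigma/2$ |
| new idle cell (type D only) | from $\frac16$ | $j$ |

The round ends at $t=15/16$, or at $t=15/32$ for type D. Up to a shift of indices, the picture for family $8$ is that for family $7$ displaced by $t$.

The *intended reactions* are these:

* At $t=0$, every cell ticks with one cell of the other family.
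* At $t=1/6$, probe $(j,y)$ reflects at post $(j+\sigma,y+h(y))$. Each post is used exactly once.
* At $t=1/4$, each probe stops its own cell.

In a D round, old cell $j$ receives index $2j$, and the cell born from its post receives index $2j-1$.

Any other pair that could react is separated horizontally by at least $1/32$. The same holds for any two particles of the same kind in one row. Indeed:

* particles of the same kind are at least $1/2$ apart;
* an outgoing probe is at least $1$ from any other post of opposite colour;
* a returning probe is at least $1/3$ from any other running cell of its family;
* idle cells of different families that are not about to tick together are at least $1/16$ apart, or $1/32$ for type D.

Chargers affect only charges, so they do not alter this picture.

**Stability.** Let $\theta$ be the time of the first *accident*, meaning an unintended reaction or the deletion, at an occupied site, of a particle other than a charger. While a particle keeps its kind, it moves as a Poisson process. Hence, outside an event of probability $C|B_m|e^{-cW}$, each piece of trajectory in the table stays, up to time $\theta$, within $\varepsilon W$ of the straight line issued from its actual starting point.

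On this event, consider the ticks, the reflections and the stops, in that order. The members of an intended pair start apart and approach at relative speed at least $1$. They cannot exchange order without sharing a column. So, unless an accident comes first, each intended reaction occurs within $C_0\varepsilon W$ of its tabulated time and place, with $C_0$ absolute.

For small enough $\varepsilon$, the separation $1/32$ then rules out any accident during the round. The final errors are also too small to move a cell across a side of $B_{m+1}$. The update rules, Lemma 3 and (2) now give (R1) and (R2) at time $s_{m+1}$.

**Martingales.** Fix an old cell $(v,j,y)$, and use the coordinate "column minus $v$ times time". Let $z_c$ be the position of the cell and $z_p$ that of its probe. Let $z_n$ be the position of the neighbour $(j+\sigma,y+h(y))$ until that neighbour ticks, and the position of its post afterwards. Define
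$$\Phi=\begin{cases}\frac12z_n+\frac12z_c&\text{before the cell's tick},\\[2pt] \frac12z_n+\frac14(3z_c-z_p)&\text{from the tick to the reflection},\\[2pt] \frac14(3z_c+z_p)&\text{from the reflection to the stop},\\[2pt] z_c&\text{after the stop.}\end{cases}$$
Consecutive expressions agree at the reaction that separates them. Each has zero drift, because $3\cdot2\sigma-6\sigma=0$. For a cell born in a D round, let $\Phi$ follow its parent until the tick, then the post, then the new cell. This also has zero drift.

Stop all these processes at $\theta$, counting the last jump but ignoring the accident it causes. Let $\xi_m(p)$ be the increment of the corresponding $\Phi$ over the round. On the good event, the initial and final values of $\Phi$ give (3).

Each $\Phi$ involves at most three particles at a time, with coefficients in $[-1,1]$. Each particle enters at most three of the $\Phi$. So $\sum_p w(p)\xi_m(p)$ is a stochastic integral against compensated jump processes, with predictable coefficients $b_i$ satisfying
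$$|b_i|\le3,\qquad \sum_i b_i^2\le9\sum_p w(p)^2 .$$
Its exponential compensator is $\int\sum_iu_i(e^{b_i}-1-b_i)\,dt$, where the rates $u_i$ are at most $14$ and the round lasts at most $W$. This is at most $CW\sum_p w(p)^2$, which proves (a). ∎

### 4.3 Old noise is averaged away

For $r<m$, let $\pi(m,r)$ be the largest entry of $P_{m-1}\cdots P_{r+1}$. The empty product is the identity.

**Lemma 5.** *With $k=k(m)$,*
$$\sum_{r<m}W_{k(r)}\,\pi(m,r)\le CkW_k .$$

*Proof.* The product describes a random walk $(j,y)$ that reads the rounds backwards in time. Multiplication on the left by a stochastic matrix does not increase the largest entry. Matrices of type D have column sums $2$, and all others have column sums $1$. So multiplication on the right increases the largest entry by at most a factor $2$ for each D round.

Consider $i$ consecutive (H, V) pairs. During them $y\bmod8$ is constant, and hence so is the V offset. The displacement in $y$ determines the number of V steps taken. The displacement in $j$ then determines the number of H steps taken. These numbers are independent $\mathrm{Bin}(i,\frac12)$ variables, so
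$$\text{the product over }i\text{ consecutive pairs has largest entry at most }1/i. \tag{4}$$

If $k(r)\in\{k,k+1\}$, then (4) gives $\pi(m,r)\le C/(m-r)$. These rounds contribute at most $CW_k\log K_{k+1}\le CkW_k$.

Now let $k(r)=l+1$ with $l>k$, and put $b=\min(l-k,\lceil2l/5\rceil)$. The walk crosses the complete levels $i=l-b+1,\dots,l$, in this order. We bound its transition probabilities across these $b$ levels, from any starting point.

In level $i$, the three M rounds first add to $y$ a uniform variable $U_i\in\{0,\dots,7\}$. Hence the V offsets $h_i$ used in the $b$ levels are independent and uniform on $\{8,16,\dots,64\}$. The total displacement in $y$ is
$$\sum_i(U_i+h_iS_i),\qquad S_i\sim\mathrm{Bin}(2K_i,\tfrac12).$$

Let $G$ be the event that $|S_i-K_i|\le K_l^{0.55}$ for all these $i$. Hoeffding's inequality gives $\mathbb P(G^c)\le2l\exp(-K_l^{0.1})$. On $G$, the displacement differs from $\sum_ih_iK_i$ by at most $l(7+64K_l^{0.55})$. This is less than $K_l^{0.6}$ when $k_0$ is large.

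On the other hand, distinct sequences $(h_i)$ give sums $\sum_i h_iK_i$ that differ by at least
$$\Big(8-\frac{56}{\Lambda-1}\Big)K_{l-b+1}\ge4K_l^{0.6}.$$
So, on $G$, a prescribed endpoint is compatible with at most one sequence $(h_i)$. That sequence has probability $8^{-b}$, and it is determined before the walk crosses the (H, V) pairs of level $l$. By (4), the endpoint has probability at most $8^{-b}/(2K_l)+\mathbb P(G^c)$. Therefore
$$\pi(m,r)\le C\,8^{-b}/K_l .$$

Level $l+1$ has at most $CK_l$ rounds. It therefore contributes at most
$$C2^l\,8^{-b}\le C2^l\big(8^{k-l}+2^{-6l/5}\big).$$
The sum over $l>k$ is at most $C2^k$. ∎

### 4.4 The clock works

The box $B^*=B_{m_*}$ and the time $s_{m_*}$ depend on $k_0$ but not on $n$. The running time $\tau_n=s_{m_*}-s_0$ tends to infinity with $n$.

**Proposition 6.** *If $k_0$ is large enough, then for all $n>k_0$ the process started from $\zeta_n$ has a particle in $B^*$ after time $\tau_n$ with probability at least $1/2$.*

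*Proof.* Say that round $m$ *succeeds* if the good event of Lemma 4(b) occurs and the configuration at time $s_{m+1}$ is $(m+1)$-regular. We bound the probability that a given round is the first to fail.

**Errors.** Put $\xi_m(p)=0$ if $p\notin I_{m+1}$ or if an earlier round failed. Define $\bar e_0=0$ and $\bar e_{m+1}=P_m\bar e_m+\xi_m$ for all labels. If the earlier rounds succeeded and the good event of round $m$ occurs, then $e_{m+1}=\bar e_{m+1}$ on $I_{m+1}$.

The squared entries of a probability vector sum to at most its largest entry. So successive conditioning with Lemma 4(a), followed by Lemma 5, gives
$$\mathbb E\,e^{\lambda\bar e_m(p)}\le\exp(C\lambda^2kW_k),\qquad|\lambda|\le1 .$$
Taking $\lambda=\pm c/k$ with $c$ small yields
$$\mathbb P\big(|\bar e_m(p)|>\varepsilon W_k\big)\le2e^{-cW_k/k}.$$
This controls (R3).

**Charges.** Fix a family and a row that meets the box of the D round of level $k$. At the first tick of this level, the root of that family and row emits two chargers. Follow each of them, switching to the occupant whenever the followed charger is deleted. The two paths are Poisson processes of rates $1$ and $14$.

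At least $4K_kW_k$ time passes before the D round starts. Outside an event of probability $Ce^{-cW_k}$, the two paths have by then moved more than $2K_kW_k$ to the left and to the right, respectively, in the frame of the family.

By (2), every relevant cell of that family and row has $|j|\le K_k$. As long as the good events of Lemma 4 occur, such a cell exists throughout the level, so it shares a site with one of the two chargers at some time. The root does so at the moment of emission. The cell is then charged, and stays charged until its D tick. This controls (R4).

**Union bound.** Level $k$ has $4K_k+4$ rounds, and its boxes have at most $CT_k^2$ sites. So the probability that some round fails is at most
$$\sum_{k>k_0}CK_kT_k^2\,e^{-c2^k/k}.$$
This is less than $1/2$ for large $k_0$, uniformly in $n$. If no round fails, the final configuration is $m_*$-regular, so $B^*$ is not empty. ∎

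## 5. One initial configuration that does not converge

We now start every process at time $0$. Let $X$ be the rightmost column of $B^*$, and let $\zeta_n'$ be the restriction of $\zeta_n$ to $\Pi=\{x\le X\}$. By autonomy, Proposition 6 also holds for $\zeta_n'$.

The occupied columns of $\zeta_n$ are congruent to $-7W_n/16$ or $-W_n/2$ modulo $W_n$. So, for large $n$, the support of $\zeta'_n$ lies in
$$[-L_n,-W_n/4]\times[-L_n,L_n],$$
where $L_n\le W_n^C$ is the half-side of $B_0$.

We need two observations.

First, a finite configuration leaves $\Pi$ in finite time almost surely. Its leftmost occupied column receives no particles, has no reactions, and so empties. The same argument then applies to each following column.

Second, start from a union of configurations $\zeta'_n$ with disjoint supports and $n\ge N$. In each row, the rightmost site visited so far advances at rate at most $168$. So the probability that some particle reaches column $-L$ by time $u$ is at most
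$$\sum_{n\ge N}(2L_n+1)\,\mathbb P\big(\mathrm{Poisson}(168u)\ge W_n/4-L\big). \tag{5}$$
For fixed $L$ and $u$, this tends to $0$ as $N\to\infty$.

Choose $n_1$ large. Given $n_1<\dots<n_{i-1}$, let $\eta^{<i}$ be the union of the corresponding $\zeta'_n$. Choose $u_i\ge\tau_{n_{i-1}}$ so that the process from $\eta^{<i}$ has left $\Pi$ by time $u_i$ with probability at least $0.99$. Then choose $n_i$ so large that:

* $W_{n_i}/4>L_{n_{i-1}}$ and $\tau_{n_i}\ge u_i$;
* the sum (5) is at most $0.01$ for $(N,L,u)=(n_i,L_{n_{i-1}},u_i)$.

Let $\eta^{\ge i}$ be the union of the $\zeta'_{n_j}$ with $j\ge i$, and let $\eta=\eta^{\ge1}$. Use the same clocks for all processes, and take $i\ge2$.

With probability at least $0.98$, two things hold at time $u_i$: the process from $\eta^{<i}$ has left $\Pi$, and the process from $\eta^{\ge i}$ has not reached column $-L_{n_{i-1}}$. In that case the processes from $\eta$ and $\eta^{\ge i}$ agree on $\Pi$ at time $u_i$, and hence at all later times.

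With probability at least $0.99$, the process from $\eta^{\ge i+1}$ has not reached column $-L_{n_i}$ by time $\tau_{n_i}$. In that case the processes from $\eta^{\ge i}$ and $\zeta'_{n_i}$ agree on $B^*$ at that time.

Proposition 6 now gives
$$\mathbb P_\eta(B^*\text{ is not empty at time }\tau_{n_i})\ge0.47 .$$
This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

As in [JKü], we realise the rotation of a model with continuous symmetry by a jump process. The new point is to use polynomial weights, for which an exact and strictly local discretisation exists. The notation of this section is independent of §§2–5.

### 6.1 The model

Put a variable $s_e\in\mathbb R^2$ on each edge of $\mathbb Z^d$. For a large integer $N\ge d$, set
$$\phi_x=\sum_{e\ni x}s_e,\qquad U(\phi)=(1+|\phi|^2)^N,\qquad M_x=\frac{\nabla U}{U}(\phi_x).$$

Let $\gamma$ denote the standard Gaussian measure on $\mathbb R^2$, and also its density. Let $\mathcal P$ be the rotation-invariant space of polynomials on $\mathbb R^2$ of degree at most $4N$. Let $\rho$ be the product of two Gauss–Hermite quadrature rules with $4N+1$ nodes each. It is a probability measure with finite support $\Sigma$. It agrees with $\gamma$ on $\mathcal P$, and elements of $\mathcal P$ are determined by their values on $\Sigma$.

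Consider Gibbs measures with a priori measure $\rho$ and weight $\prod_xU(\phi_x)$. In each edge variable, this weight belongs to $\mathcal P$. Assign to each site $x$ its $d$ edges in the positive coordinate directions. This gives a finite-range model with spins $s_x\in\Sigma^d$. We also write $\rho$ and $\gamma$ for their products.

**Lemma 7.** *For $d\ge3$ and large $N$, some translation-invariant Gibbs measure $\mu$ has $\mu(M_0)\ne0$.*

*Proof.* We use the infrared method of Fröhlich, Simon and Spencer [FSS]; see [SS] for an earlier use with polynomial weights. Work on a torus of even side $L$, at first with $\gamma$ in place of $\rho$. Write $\langle\cdot\rangle$ for the expectation.

Let $u\in\mathbb R^2$ be a unit vector and $h$ a real antisymmetric function on directed edges. Define
$$Z(h)=e^{-|h|^2/2}\int\prod_xU\big(\phi_x+(\operatorname{div}h)_x\,u\big)\,d\gamma ,$$
where $|h|^2$ counts each edge once. The two ends of an edge see $s_e+h_eu$ and $s_e-h_eu$, and
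$$e^{-h_e^2/2}\gamma(s_e)=\gamma(s_e+h_eu)^{1/2}\,\gamma(s_e-h_eu)^{1/2}.$$

Cut the torus into two halves through the midpoints of edges. Cauchy–Schwarz in the variables of the cut edges gives $Z(h)^2\le Z(h^+)Z(h^-)$. Here $h^\pm$ vanish on the cut and are obtained by reflecting $h$ from one half.

The function $Z$ is positive, continuous, and tends to $0$ at infinity. Take a maximiser with as many zero edges as possible. If it had a nonzero edge, cutting through that edge would give a maximiser with more zeros. Hence $Z(h)\le Z(0)$.

Put $\Gamma(x,y)=\langle M_x\cdot M_y\rangle$ for $x\ne y$, and $\Gamma(x,x)=\langle(\Delta U/U)(\phi_x)\rangle$. Expanding to second order and summing over two orthogonal vectors $u$ gives
$$\sum_{x,y}(\operatorname{div}h)_x(\operatorname{div}h)_y\,\Gamma(x,y)\le2|h|^2 .$$
Taking $h$ to be the gradient of a Fourier mode gives $\hat\Gamma(p)\le1/\sum_i(1-\cos p_i)$ for $p\ne0$. Since $d\ge3$,
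$$L^{-2d}\sum_{x,y}\Gamma(x,y)\ge\Gamma(0,0)-C_d, \tag{6}$$
with $C_d$ independent of $N$ and $L$.

With $r=|\phi|^2$, considering $r\le1$ and $r\ge1$ separately shows that
$$\frac{\Delta U}{U}=\frac{4N(1+Nr)}{(1+r)^2}\ge\frac{2N^2}{N+r}.$$
Gaussian integration by parts gives
$$\sum_e\langle|s_e|^2\rangle=2dL^d+\sum_x\langle\phi_x\cdot M_x\rangle\le(2d+2N)L^d .$$
Hence $\langle|\phi_0|^2\rangle\le16dN$, and Jensen's inequality gives $\Gamma(0,0)\ge2N/(1+16d)$. So the right side of (6) is at least $1$ for large $N$.

For $x\ne y$, the quantity $\Gamma(x,y)$ is a ratio of integrals of functions lying in $\mathcal P$ in each edge variable. It is therefore unchanged when $\gamma$ is replaced by $\rho$. The diagonal terms are bounded. So, in the discrete model, $\langle|L^{-d}\sum_xM_x|^2\rangle\ge1/2$ for large $L$.

By convexity and translation invariance, the same bound holds for the average of $M_x$ over any fixed box. It passes to a weak limit, which is a translation-invariant Gibbs measure. By the ergodic theorem, some ergodic component of this limit has nonzero mean of $M_0$. Ergodic components of translation-invariant Gibbs measures are Gibbs [G, Chapter 14]. ∎

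### 6.2 Rotating the discrete measure

Let $\mu$ be as in Lemma 7, and let $O_t$ rotate all edge variables by the angle $t$. For a finite set $V$ of sites, let $p_V$ be the density of the marginal of $\mu$ on $V$ with respect to $\rho$.

By the DLR equations, $p_V$ is a mixture of normalised products of factors $U(\phi_z)$. It is thus an everywhere positive polynomial lying in $\mathcal P$ in each edge variable. The consistency relations
$$\int p_{V'}\,d\rho(s_{V'\setminus V})=p_V,\qquad V\subset V',$$
hold on the grid, and hence as polynomial identities. We may replace $\rho$ by the rotation-invariant measure $\gamma$ in them. Therefore the functions $p^t_V=p_V\circ O_{-t}$ are also consistent probability densities with respect to $\rho$.

They define translation-invariant measures $\mu_t$, with $\mu_0=\mu$ and $\mu_{t+2\pi}=\mu_t$. For large $V$, the components of $M_0p_V$ lie in $\mathcal P$ in each edge variable. The same replacement then gives
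$$\mu_t(M_0)=O_t\,\mu(M_0).$$
So the minimal period is $2\pi$.

### 6.3 The dynamics

Let $w_x$ be the product of the $d+1$ factors $U(\phi_z)$ that depend on $s_x$. Let $\partial_x$ be the derivative under simultaneous rotation of the $d$ components of $s_x$. Put $g_x=\partial_xw_x/w_x$, and fix $A>\max|g_x|$.

Write $s^{x,a}$ for $s$ with $s_x$ replaced by $a$. Let $s_x$ jump to $a\in\Sigma^d$ at rate
$$c_x(s,a)=\frac{\rho(a)\,w_x(s^{x,a})}{\int w_x\,d\rho(s_x)}\,\big(A-g_x(s^{x,a})\big).$$
These rates are strictly positive, translation invariant and of finite range. They sum to $A$ over $a$, because
$$\int\partial_xw_x\,d\rho(s_x)=\int\partial_xw_x\,d\gamma(s_x)=0 .$$

If $V$ contains all sites on which $w_x$ depends, then $p_V$ equals $w_x$ times a polynomial not involving $s_x$. The same holds for $p_V^t$, because $w_x$ is invariant under $O_t$. Thus $\mu_t$ has the same single-site conditional laws as $\mu$, and $\partial_xp^t_V=g_xp^t_V$.

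Let $f$ depend only on the sites of a finite set $V_0$. Differentiating the consistency relations gives
$$\frac d{dt}\mu_t(f)=-\sum_{x\in V_0}\int f\,\partial_xp^t_{V_0}\,d\rho=-\sum_{x\in V_0}\mu_t(g_xf).$$
For the generator $\mathcal L$ of the rates $c_x$, the conditional laws give
$$\mu_t(\mathcal Lf)=\sum_{x\in V_0}\big[\mu_t((A-g_x)f)-A\mu_t(f)\big]=-\sum_{x\in V_0}\mu_t(g_xf).$$

Hence $\frac d{dt}\mu_t(f)=\mu_t(\mathcal Lf)$ for local $f$. Local functions form a core for a finite-range system, so this identity extends, in integrated form, to the domain of $\mathcal L$. It follows that $r\mapsto\mu_r(S(t-r)f)$ is constant on $[0,t]$. Thus $\mu S(t)=\mu_t$, which proves Theorem 2. ∎
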